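# REGIONS OF INSTABILITY FOR A GENERALIZED FRENKEL-KONTOROVA MODEL: THE THEOREMS OF BIRKHOFF AND MATHER IN EVERY DIMENSION

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an alternative for a generalized Frenkel-Kontorova model on $\mathbb Z^n$. For every rotation vector, either there is a minimal foliation, or every function whose gradient is close to that vector stays within a bounded distance of a locally minimal solution. No arithmetic, gap or nondegeneracy condition is assumed. As consequences, Mather's connecting theorem holds in every dimension, a single missing foliation forces positive $\mathbb Z^n$-entropy, and the entropy is positive for an open and dense set of on-site potentials. The alternative and the connecting theorem also hold for Moser's semilinear elliptic equation.

## 1. INTRODUCTION

We ask which shapes an equilibrium of the Frenkel-Kontorova (FK) model can have on large scales. We first recall the answer in dimension one and what is known in higher dimensions.

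**1.1. The 1-D model and regions of instability.** Equilibria of the 1-D FK model are orbits of an area-preserving twist map, and an invariant circle is a foliation by minimal configurations. Invariant circles confine orbits, and nothing else does. Birkhoff showed that an annulus with no invariant circle in its interior is crossed by orbits. Mather [13] showed that in such a *region of instability* one orbit can visit any prescribed sequence of Aubry-Mather sets. A missing invariant circle also forces positive topological entropy (Angenent [2]; see [9] for chains with finite range interactions).

**1.2. Moser-Bangert theory.** Moser [16] and Bangert [3] extended the theory of minimal solutions to periodic elliptic problems on $\mathbb R^n$. Much less is known about non-minimal solutions.

Under gap conditions, Rabinowitz and Stredulinsky [19] constructed locally minimal solutions which make many transitions along a coordinate direction. Their rotation vector is fixed. The closest result to Mather's theorem is due to Bessi [5]. Under a nondegeneracy condition he found solutions whose slope in $x_1$ changes in a prescribed way, and which are periodic in $x_2,\dots,x_n$. Feldman and Morfe [8] designed special planar media in which interfaces of all large shapes are pinned, and asked whether gaps by themselves imply the existence of pinned bubbles.

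**1.3. The $n$-D model.** The classical model is

$$-\frac1{2n}\sum_{\|y-x\|=1}\big(u(y)-u(x)\big)+V'(u(x))=0,\qquad x\in\mathbb Z^n, \tag{1.1}$$

with $V$ of period 1. We treat the generalized model of [11, 15, 17], defined in Section 2. Li and Cui [11] built its minimal heteroclinic solutions as building blocks for more complex ones, and obtained multitransition solutions from them in [12]. The existence of minimal foliations has been characterized by the depinning force [14] and, for minimal hypersurfaces, by a min-max energy [18].

The group $G=\mathbb Z^n\times\mathbb Z$ acts on configurations by

$$(gu)(x)=u(x+k)+l,\qquad g=(k,l).$$

A configuration is *Birkhoff* if its orbit is totally ordered. A *minimal foliation* with rotation vector $\alpha$ is a $G$-invariant, totally ordered family of minimal solutions with rotation vector $\alpha$ whose values at $0$ fill $\mathbb R$. Put

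$$\Omega=\{\alpha\in\mathbb R^n:\ \text{there is no minimal foliation with rotation vector }\alpha\}.$$

A solution is *$\rho$-minimal* if no finitely supported perturbation of sup norm at most $\rho$ lowers its energy.

**1.4. Main results.** Assume (S1)–(S3) of Section 2, and let $n\ge1$.

**Theorem 1.1.** *For each $\alpha\in\mathbb R^n$ exactly one of the following holds.*

*(A) There is a minimal foliation with rotation vector $\alpha$.*

*(B) There are $\delta,C,\rho>0$ such that, whenever $\varphi(x)-\alpha\cdot x$ is $\delta$-Lipschitz, some $\rho$-minimal solution $u$ satisfies $|u-\varphi|\le C$ everywhere.*

In particular $\Omega$ is open. Its components play the role of the regions of instability.

**Theorem 1.2.** *Let $K\subset\Omega$ be compact. There are $R,C,\rho>0$ with the following property. Suppose that $\varphi:\mathbb R^n\to\mathbb R$ and that for each $j\in\mathbb Z^n$ there is $\alpha\in K$ with*

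$$|\varphi(j+x)-\varphi(j)-\alpha\cdot x|\le\tfrac12\qquad\text{for }|x|\le R. \tag{1.2}$$

*Then there is a $\rho$-minimal solution $u$ with $|u-\varphi|\le C$. Moreover, if $\varphi$ is affine with a fixed slope on balls $B(j_k,L_k)$ with $L_k\to\infty$, then every limit of $u(\cdot+j_k)-\lfloor\varphi(j_k)\rfloor$ is a minimal solution.*

Condition (1.2) holds for $\varphi(x)=\varepsilon^{-1}f(\varepsilon x)$ with $\varepsilon$ small, if $\nabla f$ is uniformly continuous and takes values in $K$. If $K$ is convex, mollification shows that every Lipschitz function with gradient in $K$ is shadowed. Thus, over $\Omega$, the equation imposes no condition on the macroscopic profile.

**Theorem 1.3.** *Let $U$ be a component of $\Omega$, and let $\alpha_k\in\overline U$ and $\varepsilon_k,L_k>0$ be given for $k\ge1$. There are a solution $u$, sites $j_k$ with $|j_1|<|j_2|<\cdots$, and minimal Birkhoff solutions $m_k$ with rotation vectors $\alpha_k$, such that $|u-m_k|\le\varepsilon_k$ on $B(j_k,L_k)$ for every $k$.*

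**Theorem 1.4.** *(1) If $\Omega\ne\emptyset$, then for some $\rho,L>0$ the shift action of $\mathbb Z^n$ has positive topological entropy on the compact space of $\rho$-minimal solutions with nearest-neighbour increments at most $L$, taken modulo integers.*

*(2) Add an on-site potential $V\in C^\infty(\mathbb R/\mathbb Z)$ to the model. Then $\Omega\neq\emptyset$ for an open and dense set of $V$, and $\Omega$ is dense for a residual set of $V$.*

Entropy is counted here per unit of $n$-dimensional volume, so solutions that are periodic in some direction cannot produce it. Part (2) includes arbitrarily weak potentials in (1.1). We do not claim a converse to (1). Our results also leave open Bangert's question of whether plane-like global minimizers are Birkhoff.

The one-dimensional proofs use planar topology or the order of the sites on a line. We replace these by two facts. The first, Proposition 3.1, says that a Birkhoff configuration which is minimal from one side is minimal. It takes the place of area preservation in Birkhoff's argument. The second, Proposition 4.3, builds a foliation by Perron's method unless there is a subsolution shaped like a cap. Resonant rotation vectors are handled by a compactness argument over all total orders of the resonance lattice. The use of sub- and supersolutions to produce chaos goes back to Angenent [1], and barriers are patched together in [8].

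Section 2 fixes the setting, and Sections 3 and 4 prove the two facts above. Theorems 1.1–1.3 are proved in Section 5 and Theorem 1.4 in Section 6. Section 7 treats Moser's equation.

## 2. PRELIMINARY

Let $\|x\|=\sum|x_i|$ and $B_0^r=\{x\in\mathbb Z^n:\|x\|\le r\}$ with $r\ge1$. As in [11], the local potential $s\in C^2(\mathbb R^{B_0^r})$ satisfies:

- **(S1)** $s(u+1)=s(u)$;
- **(S2)** $s$ is bounded below, and $s(u)\to\infty$ as $|u(x)-u(y)|\to\infty$ for neighbours $x,y$;
- **(S3)** $\partial_x\partial_ys\le0$ for $x\ne y$, and $\partial_0\partial_ys<0$ for $\|y\|=1$.

Put $S_j(u)=s(u(j+\cdot))$ and $E_x(u)=\sum_j\partial_xS_j(u)$. A *solution* satisfies $E_x(u)=0$ for all $x$. The number $E_x(u)$ depends only on the values of $u$ within distance $2r$ of $x$. We write $D^+$ for the $2r$-neighbourhood of a set $D$.

Call $z$ a *perturbation* of $u$ if $z-u$ has finite support, and then put

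$$W(z,u)=\sum_j\big(S_j(z)-S_j(u)\big).$$

A configuration $u$ is *minimal* if $W(z,u)\ge0$ for all perturbations $z$. It is a *super-minimizer* if this holds for all perturbations $z\ge u$, and a *sub-minimizer* if it holds for all $z\le u$. If $a\le u\le b$ and it holds for all perturbations with $a\le z\le b$, we say that $u$ *minimizes in the corridor* $[a,b]$.

Convergence is pointwise. We write $\wedge,\vee$ for minimum and maximum, and $u<v$ for strict inequality at every site. For $g=(k,l)$ put $\chi_\alpha(g)=\alpha\cdot k+l$.

We use four standard facts; see [10, 17] and [11, Lemmas 2.5, 2.6, 2.8 and Theorem 5.7].

**(F1)** If $u\le v$ and $u(x)=v(x)$, then $E_x(v)\le E_x(u)$. The inequality is strict if $u\neq v$ at a nearest neighbour of $x$. Hence solutions $u\le v$ satisfy $u<v$ or $u=v$.

**(F2)** $S_j(u\wedge v)+S_j(u\vee v)\le S_j(u)+S_j(v)$. So for a perturbation $z$ of $u$,

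$$W(z\wedge m,u)+W(z\vee m,m)\le W(z,u)\quad\text{if }m\ge u, \tag{2.1}$$

$$W(z\vee m,u)+W(z\wedge m,m)\le W(z,u)\quad\text{if }m\le u. \tag{2.2}$$

**(F3)** A Birkhoff configuration $u$ has a rotation vector $\alpha$. The oscillation of $u(x)-\alpha\cdot x$ is at most 1, and $gu\ge u$ whenever $\chi_\alpha(g)>0$.

**(F4)** Every $\alpha$ is the rotation vector of a minimal Birkhoff solution.

The hypotheses are invariant under replacing $s(u)$ by $s(-u)$. So each statement below has a mirror image, which we use freely.

**Lemma 2.1.** *Let $\alpha\notin\Omega$, let $D$ be finite, and suppose $E_x(u)\le0$ on $D$. Then*

$$\max_D\,(u-\alpha\cdot x)\le1+\max_{D^+\setminus D}(u-\alpha\cdot x).$$

**Proof:** Evaluation at any site is an increasing bijection from the foliation onto $\mathbb R$. So there is a lowest leaf $m$ with $m\ge u$ on $D^+$, and it touches $u$ there. By (F1), contact at a site of $D$ spreads to its neighbours. Hence there is contact in $D^+\setminus D$. Now apply (F3) to $m$. □

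## 3. ONE-SIDED MINIMIZERS

**Proposition 3.1.** *A Birkhoff super-minimizer is minimal.*

**Proof:** Let $b$ be a Birkhoff super-minimizer which is not minimal. By (2.1) with $m=u=b$, there is a perturbation $z\le b$ with $W(z,b)=-\delta<0$. Let $z-b$ be supported in a cube $Q$, and choose an integer $M$ with $z\ge b-M$.

Let $B$ be a cube of large side $T$. Place $N\ge cT^n$ translates $Q_1,\dots,Q_N$ of $Q$ in $B$, at distance more than $4r$ from each other and from the complement of $B$. Since $b$ is Birkhoff, there are $g_i\in G$ such that

$$u_i=g_ib\in[b,b+1],$$

and $z_i=g_iz$ differs from $u_i$ only in $Q_i$. Number them so that

$$u_0:=b-M\le u_1\le\dots\le u_N\le u_{N+1}:=b+1 .$$

Every $u_j$ is a super-minimizer, and $u_0\le z_i\le u_i$.

We cut each $z_i$ into layers. For $1\le j\le i$ let $z_{ij}=(z_i\wedge u_j)\vee u_{j-1}$. It equals $u_j$ outside $Q_i$. By (2.2),

$$W(z_{ij},u_j)\le W(z_i\wedge u_j,u_j)-W(z_i\wedge u_{j-1},u_{j-1}).$$

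Summing over $j$ gives

$$\sum_{j=1}^iW(z_{ij},u_j)\le W(z_i,u_i)=-\delta. \tag{3.1}$$

For $1\le j\le N+1$, let $\tilde u_j$ equal $u_j$ in $B$ and $u_{j-1}$ outside $B$. Let $y_j$ equal $z_{ij}$ on each $Q_i$ with $i\ge j$, and $\tilde u_j$ elsewhere. Then $y_j\ge u_{j-1}$, so

$$0\le W(y_j,u_{j-1})=W(\tilde u_j,u_{j-1})+\sum_{i\ge j}W(z_{ij},u_j). \tag{3.2}$$

By (F3) and (S1), the derivatives of the $S_x$ are uniformly bounded on $[b-M,b+1]$. Hence

$$W(\tilde u_j,u_{j-1})\le\sum_{x\in B}\big(S_x(u_j)-S_x(u_{j-1})\big)+C\sum_{x\in\partial B}(u_j-u_{j-1})(x), \tag{3.3}$$

where $\partial B$ is the set of sites within $2r$ of both $B$ and its complement. The constant $C$ does not depend on $j$ or $T$.

Sum over $j$. The first term on the right of (3.3) telescopes to $0$ by (S1). The second telescopes to $C(M+1)\,\#\partial B$. With (3.1) and (3.2) we get

$$0\le C'T^{n-1}-c\,\delta\, T^n,$$

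which is false for large $T$. □

**Lemma 3.2.** *For $i$ in a countable set, let $u_i$ minimize in a corridor which contains a minimal configuration $m_i$. If $\ell=\inf_i(u_i\wedge m_i)$ is finite, it is a super-minimizer. In particular, a finite-valued infimum of countably many minimal configurations is a super-minimizer.*

**Proof:** Let $z\ge\ell$ be a perturbation of $\ell$. By (2.1), replacing $z$ by $z\wedge m_i$ does not increase $W(z,\ell)$. After this replacement $z\vee u_i$ lies in the $i$th corridor, so replacing $z$ by $z\wedge u_i$ does not increase it either. Running through all $i$, we make $z$ decrease to $\ell$. Hence the original $z$ satisfies $W(z,\ell)\ge0$. □

**Proposition 3.3.** *Let $P=\{g:\chi_\alpha(g)\ge0\}$. Let $a\le b$ be at bounded distance from $\alpha\cdot x$, with $ga\ge a$ and $gb\ge b$ for $g\in P$. Suppose that $[a,b]$ contains a minimal configuration $m$. Then every $u$ which minimizes in $[a,b]$ is minimal. Moreover, the closure of $Gu$ contains a minimal Birkhoff solution with rotation vector $\alpha$.*

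**Proof:** Put

$$\ell=\inf_{g\in P}g(u\wedge m),\qquad \ell'=\sup_{g\in-P}g(u\vee m).$$

Then $a\le\ell\le u\le\ell'\le b$. Both $\ell$ and $\ell'$ are Birkhoff, because $P+P\subset P$ and $P\cup-P=G$. By Lemma 3.2, Proposition 3.1 and their mirror images, both are minimal.

By (2.1) and (2.2), truncating a perturbation of $u$ between $\ell$ and $\ell'$ does not raise its energy. The truncation lies in $[a,b]$. Hence $u$ is minimal.

In the same way $\ell_1=\inf_{g\in P}gu$ is minimal and Birkhoff. Choose $g_k\in P$ with $(g_ku)(0)\to\ell_1(0)$. A subsequence of $g_ku$ converges to a solution which lies above $\ell_1$ and touches it at $0$. By (F1) this solution is $\ell_1$. □

## 4. CONSTRUCTION OF MINIMAL FOLIATIONS

A *patch over* $\psi$ is a configuration $u\ge\psi$ such that $\{u>\psi\}$ is finite and $E_x(u)<0$ on this set. A *barrier* is a configuration over which there is no patch other than itself.

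**Lemma 4.1.**

*(a) If $u,u'$ are patches over $\psi,\psi'$, then $u\vee u'$ is a patch over $\psi\vee\psi'$. In particular, a barrier above $\psi$ lies above every patch over $\psi$.*

*(b) A patch over a patch over $\psi$ is a patch over $\psi$.*

*(c) If $u$ is a patch over $\psi$ and $\psi_k\to\psi$, then for large $k$ there are patches $u_k$ over $\psi_k$ with $u_k\to u$. In particular, limits of barriers are barriers.*

*(d) If the supremum $\hat\psi$ of all patches over $\psi$ is finite, it is the least barrier above $\psi$, and it is the limit of an increasing sequence of patches over $\psi$.*

*(e) Barriers are super-minimizers.*

**Proof:** Parts (a) and (b) follow from (F1).

For (c), take $u_k=u\vee\psi_k$ on $\{u>\psi\}$ and $u_k=\psi_k$ elsewhere. The finitely many strict inequalities $E_x(u)<0$ persist for large $k$.

For (d), part (a) gives patches $u_k\uparrow\hat\psi$. By (c), a patch over $\hat\psi$ is a limit of patches over the $u_k$. These lie below $\hat\psi$ by (b). So $\hat\psi$ is a barrier, and it is the least one above $\psi$ by (a).

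For (e), suppose that $z\ge b$, that $z=b$ outside a finite set $D$, and that $W(z,b)<0$. For small $\varepsilon>0$, minimize

$$W(z',b)+\varepsilon\sum_x(z'-b)(x)$$

over all $z'\ge b$ which equal $b$ outside $D$. The minimum is negative, and it is attained because $s$ is bounded below. The minimizer satisfies $E_x=-\varepsilon$ wherever it exceeds $b$. So it is a nontrivial patch over $b$. □

A *total order* on an abelian group will always be translation invariant. The next lemma is of the same kind as the geometric lemma of Bieri and Strebel [6] and the construction of finite closed sets in bootstrap percolation [7].

**Lemma 4.2.** *Let $H\cong\mathbb Z^q$ and let $A\subset H$ be finite. There is a finite nonempty $B\subset H$ such that each $h\in B$ admits a total order $\prec$ on $H$ with*

$$h+g\in B\qquad\text{for all }g\in A\text{ with }g\preceq0 .$$

**Proof:** We may assume that $q\ge1$ and that $A$ spans $\mathbb R^q$. Let

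$$Z=\Big\{\sum_{g\in A}t_gg:\ |t_g|<2\Big\},\qquad B=Z\cap H .$$

For $h\in B$, the function $\lambda\mapsto2\sum_{g\in A}\log\cosh\langle\lambda,g\rangle-\langle\lambda,h\rangle$ is coercive. At a minimum point,

$$h=\sum_{g\in A}t_gg,\qquad t_g=2\tanh\langle\lambda,g\rangle .$$

Order $H$ by the value of $\langle\lambda,\cdot\rangle$, and break ties lexicographically. If $g\in A$ and $g\preceq0$, then $-2<t_g\le0$. So $|t_g+1|<2$, and $h+g\in Z$. □

**Proposition 4.3.** *Suppose that all patches over $\psi(x)=\alpha\cdot x$ lie below $\psi+C$ for some constant $C$. Then there is a minimal foliation with rotation vector $\alpha$.*

**Proof:** *Step 1. A maximal chain.* The map $\psi\mapsto\hat\psi$ is monotone and commutes with $G$. Since $g\psi=\psi+\chi_\alpha(g)$, the barrier $\hat\psi$ is Birkhoff, with rotation vector $\alpha$.

By Zorn's lemma, its orbit is contained in a maximal $G$-invariant, totally ordered set $X$ of barriers. The elements of $X$ are Birkhoff with rotation vector $\alpha$. They are minimal by Lemma 4.1(e) and Proposition 3.1, and so strictly ordered by (F1).

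By Lemma 4.1(c) and maximality, $X$ is closed. By (F3), the set $\{u(0):u\in X\}$ is then closed. We must show that it is $\mathbb R$.

If it is not, $X$ has two consecutive elements $v<w$. As $G$ acts on $X$ preserving the order, $v$ and $w$ have the same stabilizer $H$, and

$$gv\ge w\quad\text{or}\quad gw\le v\qquad\text{for }g\notin H. \tag{4.1}$$

Let $\eta$ vanish outside the site $0$, with $0<\eta(0)<w(0)-v(0)$. For $S\subset H$ put

$$\psi_S=v\vee\max_{h\in S}h(v+\eta).$$

Then $\psi_S\le w$, and $h\psi_S=\psi_{h+S}$ for $h\in H$.

*Step 2. Each order gives a patch.* Let $\prec$ be a total order on $H$, and let $b$ be the least barrier above $\psi_{\{h\preceq0\}}$. Since $w$ is a barrier, $b$ exists and $v\le b\le w$. Also $b\ne v$, and $hb\ge b$ for $h\succ0$.

Together with (4.1), this shows that $X\cup Gb$ is totally ordered. By maximality $b\in X$, and therefore $b=w$.

By Lemma 4.1(d), some patch over $\psi_{\{h\preceq0\}}$ exceeds $v+\eta$ on $\operatorname{supp}\eta$. By Lemma 4.1(c), there are then a *finite* set $S\subset\{h\preceq0\}$ and a patch $u$ over $\psi_S$ with

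$$u>v+\eta\quad\text{on }\operatorname{supp}\eta. \tag{4.2}$$

*Step 3. The patches support each other.* The total orders form a compact subset of $\{0,1\}^H$, and the condition $S\subset\{h\preceq0\}$ is open. So Step 2 provides finitely many pairs $(S_i,u_i)$ such that every total order has $S_i\subset\{h\preceq0\}$ for some $i$.

Apply Lemma 4.2 with $A=\bigcup S_i$. For each $h\in B$ we obtain an index $i(h)$ with $h+S_{i(h)}\subset B$. By Lemma 4.1(a),

$$U=\psi_B\vee\max_{h\in B}hu_{i(h)}$$

is a patch over $\psi_B$. By (4.2), $U>\psi_B$ wherever $\psi_B>v$. Hence

$$\{U>v\}=\{U>\psi_B\}\neq\emptyset .$$

So $U$ is a nontrivial patch over $v$. This is impossible, because $v$ is a barrier. □

## 5. SOLUTIONS WITH A PRESCRIBED PROFILE

A *cap* of slope $\alpha$ consists of a finite set $D\ni0$ and a function $\kappa$ on $D^+$ such that

$$E_x(\kappa)<0\ \text{ on }D,\qquad \kappa(0)\ge5,\qquad\kappa(x)\le\alpha\cdot x+1\ \text{ on }D^+\setminus D.$$

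A *cup* is the mirror image of a cap.

**Corollary 5.1.** *If $\alpha\in\Omega$, there are a cap and a cup of slope $\alpha$. If $\alpha\notin\Omega$, there is neither.*

**Proof:** Let $\alpha\in\Omega$. By Proposition 4.3, some patch $u$ over $\alpha\cdot x$ has $u(k)\ge\alpha\cdot k+5$ at some site $k$. Choose $g=(k,l)$ with $0\le\chi_\alpha(g)<1$. Then $gu$ restricts to a cap. Cups are obtained by symmetry. The second assertion follows from Lemma 2.1. □

We say that a cap of slope $\alpha$ *fits* $\varphi$ at $j$ if

$$|\varphi(j+x)-\varphi(j)-\alpha\cdot x|\le1\qquad\text{for }x\in D^+ .$$

The *placed cap* is the function on $j+D^+$ given by $\kappa_j(j+x)=\kappa(x)+\lfloor\varphi(j)\rfloor$.

**Lemma 5.2.** *At each site $j$, place one or more caps which fit $\varphi$ at $j$, so that each site is covered by finitely many placed caps. Let $a$ be their pointwise maximum. Then $E_y(a)<0$ at every site $y$, and*

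$$\varphi(y)\le a(y)\le\varphi(y)+1+\max(\kappa-\alpha\cdot x),$$

*where the last maximum runs over the caps that cover $y$.*

**Proof:** A cap placed at $y$ gives $a(y)>\varphi(y)+3$. On its rim $j+(D^+\setminus D)$, every placed cap is at most $\varphi+2$. So $a(y)=\kappa_j(y)$ for a placed cap with $y\in j+D$. Since $a\ge\kappa_j$ on $j+D^+$, (F1) gives $E_y(a)\le E_y(\kappa_j)<0$. The upper bound follows from the fitting condition. □

We call $a$ a *lower wall* built on $\varphi$. Cups give *upper walls* in the same way.

Let $a<b$ be a lower and an upper wall. Minimize over growing cubes, within $[a,b]$ and with the values of $a$ outside, and pass to a limit. This gives a configuration $u$ which minimizes in $[a,b]$. If $u(y)=a(y)$, minimality gives $E_y(u)\ge0$, whereas (F1) gives $E_y(u)\le E_y(a)<0$. The same argument applies to $b$. Hence

$$a<u<b,\qquad\text{and }u\text{ is a solution.} \tag{5.1}$$

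Fix a finite family $\mathcal C$ of caps and cups, a number $N$ and a slope $\alpha$. For $\varphi=\alpha\cdot x+c$, build a lower wall $a$ on $\varphi-N$ and an upper wall $b$ on $\varphi+N$, placing at each site all members of $\mathcal C$ that fit. If $a\le\varphi-1$ and $b\ge\varphi+1$, we call $[a,b]$ an *affine corridor*.

**Lemma 5.3.** *Let $L_k\to\infty$. Suppose that on $B(0,L_k)$ the configuration $u_k$ lies in, and minimizes in, an affine corridor with data $\mathcal C,N,\alpha$ and $c_k\in[0,1]$. Then every limit of $u_k$ is minimal, and its orbit closure contains a minimal Birkhoff solution with rotation vector $\alpha$.*

**Proof:** The same members of $\mathcal C$ are placed at all sites. If $\alpha\cdot k+l\ge0$, then

$$\lfloor\alpha\cdot(j+k)+c\rfloor+l\ge\lfloor\alpha\cdot j+c\rfloor$$

for every real $c$, and the same holds for ceilings. So both walls increase under each $g$ with $\chi_\alpha(g)\ge0$.

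On a bounded set there are only finitely many possibilities for the walls. Along a subsequence they are therefore eventually constant on each bounded set, and the limit of $u_k$ minimizes in the limiting corridor. By (F3) and (F4), this corridor contains a minimal solution. Apply Proposition 3.3. □

**Proof of Theorem 1.2:** A cap or cup of slope $\alpha$ with $D^+\subset B(0,R_\alpha)$ fits $\varphi$ at $j$ as soon as (1.2) holds with $R\ge R_\alpha$ and with a slope within $1/(2R_\alpha)$ of $\alpha$. By Corollary 5.1 and compactness, there are a finite family $\mathcal C$ and a radius $R$ such that (1.2) makes some cap and some cup of $\mathcal C$ fit at each site.

Build $a$ on $\varphi-N$ and $b$ on $\varphi+N$, using all members of $\mathcal C$ that fit. By Lemma 5.2, for $N$ large depending only on $\mathcal C$,

$$\varphi-N\le a\le\varphi-1,\qquad\varphi+1\le b\le\varphi+N.$$

Let $u$ be given by (5.1). Then $|u-\varphi|\le N$.

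Choose $\rho>0$ so that, for each cap of $\mathcal C$ and each $x\in D$, the inequality $E_x(\kappa)<0$ survives raising $\kappa(x)$ by any amount up to $\rho$. Require the same for cups. By (F1) and $E_y(u)=0$, we get $a+\rho<u<b-\rho$. So $u$ is $\rho$-minimal. The last assertion follows from Lemma 5.3. □

**Proof of Theorem 1.1:** If (A) fails, Theorem 1.2 with $K=\{\alpha\}$ gives (B), with $\delta=1/(2R)$. If (B) holds, apply it to

$$\varphi=\alpha\cdot x+(2C+2-\delta|x|)_+ .$$

The resulting solution violates the inequality of Lemma 2.1 on a large ball. So (A) fails. □

**Proof of Theorem 1.3:** By (F3), normalized minimal Birkhoff solutions whose rotation vectors tend to $\alpha_k$ subconverge to one with rotation vector $\alpha_k$. So, after halving $\varepsilon_k$, we may assume that all $\alpha_k$ lie in $U$.

Choose a smooth path $\gamma:[0,\infty)\to U$ with $\gamma(k)=\alpha_k$ for $k\ge1$. Let $\mathcal C_k,R_k,N_k$ be the data of the proof of Theorem 1.2 for $K=\gamma([0,k+1])$, chosen to increase with $k$. Let $N(t)$ be smooth, with $N\ge N_{k+1}$ on $[k,k+1]$. Put

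$$\varphi^\pm(x)=\gamma(\tau(|x|))\cdot x\pm N(\tau(|x|)).$$

Here $\tau$ is smooth and nondecreasing, and equals $k$ on an interval $I_k$ of length greater than $R_{k+2}$, for $k=0,1,\dots$, with $0\in I_0$.

Since $\int^\infty dt/t=\infty$, we can make $t\tau'(t)$ as small as we wish between $I_k$ and $I_{k+1}$, whatever the lengths of the $I_k$. We do this so that

$$|\nabla\varphi^\pm-\gamma(\tau(|j|))|\le\frac1{2R_k}\quad\text{on }B(j,R_k),\qquad\text{whenever }k\le\tau(|j|)<k+1 .$$

At such a site $j$, place all fitting caps of $\mathcal C_k$ on $\varphi^-$ and all fitting cups of $\mathcal C_k$ on $\varphi^+$. This site is covered only by members of $\mathcal C_{k+1}$. So the walls $a,b$ of Lemma 5.2 satisfy

$$a+1\le\gamma(\tau(|x|))\cdot x\le b-1,$$

and (5.1) gives a solution $u$.

Deep inside the shell $\{|x|\in I_k\}$, the corridor is affine with data $\mathcal C_k,N(k),\alpha_k$. These data do not depend on the length of $I_k$. If $I_k$ is long enough, Lemma 5.3 and compactness give a ball of radius $L_k$ in this shell on which $u$ is within $\varepsilon_k$ of a minimal Birkhoff solution with rotation vector $\alpha_k$. □

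**Remark 5.4.** For (1.1), property (F3) bounds the first term by 1 on every Birkhoff configuration. So $\Omega=\mathbb R^n$ as soon as $\max|V'|>1$. In that case every Lipschitz function is within a bounded distance of a locally minimal solution.

## 6. SPATIAL ENTROPY

**Proof of Theorem 1.4(1):** Take $\alpha\in\Omega$, with the constants $\delta,C,\rho$ of (B). Fix an integer $M$ with $\delta M\ge4C+1$. For $\sigma\in\{0,1\}^{\mathbb Z^n}$, let $u_\sigma$ shadow

$$\varphi_\sigma(x)=\alpha\cdot x+\delta\sum_j\sigma_j\,(M-|x-2Mj|)_+ .$$

These solutions have uniformly bounded increments. If $\sigma_j\ne\sigma'_j$, the values of $u(2Mj)-u(2Mj+Me_1)$ for $u_\sigma$ and $u_{\sigma'}$ differ by at least 1. So some nearest-neighbour increment on this segment differs by at least $1/M$. The entropy is therefore at least $(2M)^{-n}\log2$. □

**Proof of Theorem 1.4(2):** Let $s_V(u)=s(u)+V(u(0))$, and let $O\subset\mathbb R^n$ be open and nonempty. By Baire's theorem it suffices to show that the set of $V$ for which $\Omega$ meets $O$ is open and dense. It is open by Corollary 5.1, because a cap survives small changes of $V$. Since $s$ is arbitrary, for density it is enough to find arbitrarily small such $V$.

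*Step 1. Reduction.* Take a rational $\alpha_0\in O$. Order the elements $g=(k,l)$ of $G$ lexicographically by $(\chi_{\alpha_0}(g),k_1,\dots,k_n)$. The convex subgroups form a chain

$$G=G_0\supset G_1\supset\dots\supset G_{n+1}=0$$

with infinite cyclic quotients. Let $\mathcal M$ be the set of minimal $u$ with $gu\ge u$ for all $g\succ0$.

If $u,u'\in\mathcal M$, then $u\wedge u'$ is minimal by Lemma 3.2 and Proposition 3.1. So $\mathcal M$ is strictly ordered, by (F1).

Put $\alpha_t=\alpha_0+(t,t^2,\dots,t^n)$. By (F3), limits as $t\downarrow0$ of minimal Birkhoff solutions with rotation vectors $\alpha_t$ belong to $\mathcal M$. Thus $\mathcal M\ne\emptyset$. Moreover,

$$\{u(0):u\in\mathcal M\}\ne\mathbb R\quad\Longrightarrow\quad\alpha_t\in\Omega\ \text{ for all small }t>0. \tag{6.1}$$

We arrange the left side of (6.1) by finitely many small perturbations.

*Step 2. One perturbation.* Take $u\in\mathcal M$. Its stabilizer is convex, so it is $H=G_p$ for some $p\ge1$. Let $g\succ0$ generate $G_{p-1}$ modulo $H$. Then $u<gu$ are consecutive in $Gu$. So no value of $u$ lies in $I+\mathbb Z$, where $I=(u(0),gu(0))$.

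Choose a small smooth $V\ge0$ which is positive exactly on $I+\mathbb Z$. The translates of $u$ remain minimal for $s_V$. We claim that no $H$-invariant minimal configuration $m$ of $s_V$ satisfies $u<m<gu$.

Suppose there is one. Let $H'\subset\mathbb Z^n$ be the projection of $H$, and let $q$ be its rank. For $x\in\mathbb Z^n/H'$, the intervals $(u(x),gu(x))$ are disjoint modulo 1. So $d=m-u$ has sum at most 1 over $\mathbb Z^n/H'$, and sum $O(T^q)$ over a ball of radius $3T$. Hence some ball $B$, centred at $0$ and of radius between $T$ and $2T$, has $\sum_{\partial B}d=O(T^{q-1})$.

Exchange $u$ and $m$ inside $B$. Use the minimality of $u$ for $s$ and that of $m$ for $s_V$, and add the two inequalities. The interior terms involving $s$ cancel, and we get

$$\sum_{x\in B}V(m(x))\le C\sum_{\partial B}d=O(T^{q-1}).$$

The left side is at least $V(m(0))\,\#(H'\cap B)\ge cT^q$. This contradiction proves the claim.

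*Step 3. Iteration.* Consider the set $\mathcal M$ for $s_V$. If it has no element strictly between $u$ and $gu$, then its values at $0$ omit $I$, and (6.1) applies. Otherwise it has such an element $u'$. The stabilizer of $u'$ is contained in $H$, and by the claim it is not $H$. Repeat Step 2 with $s_V$ and $u'$. The stabilizer shrinks each time, so the process stops after at most $n+1$ rounds. □

## 7. GENERALIZATION TO MOSER'S EQUATION

Let $F\in C^2(\mathbb R^{n+1}/\mathbb Z^{n+1})$, and consider the equation studied in [5, 19]:

$$-\Delta u+F_u(x,u)=0\qquad\text{in }\mathbb R^n, \tag{7.1}$$

with energy density $e(u)=\frac12|\nabla u|^2+F(x,u)$. Configurations are now continuous functions and convergence is locally uniform. Perturbations are compactly supported $H^1$ changes, and "finite set" means "bounded set". Bangert [4] showed that a large bump in the integrand can rule out minimal foliations. The next theorem shows that a cap is always the cause.

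**Theorem 7.1.** *Theorems 1.1–1.3, Theorem 1.4(1) with the bound $|\nabla u|\le L$, and Corollary 5.1 hold for (7.1).*

**Proof:** We go through the places where the lattice was used. Put $M_0=1+\sup|F_u|$.

*(i) Basic facts.* Inequalities (2.1) and (2.2) hold with equality. The strong maximum principle orders solutions strictly. By Moser [16], (F4) holds, and (F3) holds for minimal Birkhoff solutions with the bound 1 replaced by a locally bounded $c(\alpha)$. We enlarge the corridors, the heights of the caps and the height of the tent in the proof of Theorem 1.1 accordingly. A function at bounded distance from a plane with bounded Laplacian is Lipschitz.

*(ii) Proposition 3.1.* It is needed only for Lipschitz $b$, and we may take $z$ bounded relative to $b$. Put

$$\tilde u_j=u_{j-1}+\zeta\,(u_j-u_{j-1}),$$

where $\zeta$ is a cutoff equal to 1 on $B$ and supported in its unit neighbourhood. By convexity of $|p|^2$ and the gradient bound,

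$$W(\tilde u_j,u_{j-1})\le\int\zeta\,\big(e(u_j)-e(u_{j-1})\big)+C\int_{\operatorname{supp}\zeta\setminus B}(u_j-u_{j-1}).$$

This replaces (3.3). In Lemma 3.2 the last step uses lower semicontinuity of the energy. In Proposition 3.3 the functions $\ell,\ell',\ell_1$ are Lipschitz, being envelopes of uniformly Lipschitz families.

*(iii) Patches.* We require $-\Delta u+F_u(x,u)\le-\varepsilon$ on $\{u>\psi\}$ in the viscosity sense, for some $\varepsilon>0$. If this holds for $u$ at a point, it holds there for every function touching $u$ from above. This gives Lemma 4.1(a) and (b). In (c), use $(u-\delta_k)\vee\psi_k$ on $D=\{u>\psi\}$, where $\delta_k\to0$ and $\delta_k>\sup_{\overline D}|\psi_k-\psi|$.

We consider only barriers with $|\Delta b|\le M_0$. Part (e) follows as before, since the solution of the obstacle problem with such an obstacle in a ball is continuous. In Proposition 4.3 we take $\eta\ge0$ smooth, nonzero, supported near $0$ and so small that $|\Delta\eta|\le1$ and $v+\eta<w$. Every obstacle $\psi$ to which (d) is applied then has $\Delta\psi\ge-M_0$, and $\hat\psi$ is locally bounded.

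*(iv) Lemma 4.1(d).* We must check that $\hat\psi$ is continuous. It is an increasing limit of patches, so it is lower semicontinuous and $\Delta\hat\psi\ge-M_0$ in distributions.

It is also a viscosity supersolution of (7.1). Otherwise there is a smooth strict subsolution $\phi$ in a small ball which exceeds $\hat\psi$ at the centre and lies strictly below $\hat\psi$ on the boundary. By compactness, some patch $u$ exceeds $\phi$ on the boundary. Replacing $u$ by $u\vee\phi$ in the ball gives a patch exceeding $\hat\psi$, which is impossible.

So $\hat\psi-M_0|x|^2/2n$ is superharmonic and $|\Delta\hat\psi|\le M_0$. It follows that $\hat\psi\in C^1$. By Dini's theorem the patches converge locally uniformly, and the proof of (d) applies.

*(v) Caps.* We require $\kappa\ge\alpha\cdot x+5$ on the whole cube $[0,1]^n$. Caps are still placed at lattice points. If $\alpha\in\Omega$, there are patches $u$ over planes $\psi=\alpha\cdot x+c$, $0\le c<1$, for which $f=u-\psi$ is arbitrarily large at some point of this cube. We have $f\ge0$ and $\Delta f\ge-M_0$.

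Solve $\Delta z=M_0$ in $B(0,2\sqrt n)$ with boundary values $f$. By comparison with the harmonic extension of $f$ and Harnack's inequality, $z$ is arbitrarily large on the whole cube. Replacing $u$ by $u\vee(\psi+z)$ in the ball gives a patch, and hence a cap. The walls of Lemma 5.2 are continuous, because the maximum is never attained near a rim.

*(vi) Corridors.* Given walls $a<b$, let $\tilde F(x,z)$ equal $F(x,z)$ for $a(x)\le z\le b(x)$, and extend it affinely in $z$ as a $C^1$ function. Minimize the corresponding energy on a ball, with boundary values $a$. For a minimizer $u$, the function $a-u$ is subharmonic on $\{u<a\}$, and $u-b$ is subharmonic on $\{u>b\}$. So $a\le u\le b$, and $u$ solves (7.1). Interior estimates let the ball grow to $\mathbb R^n$, and give the convergence in Lemma 5.3.

Finally, for a finite family of caps, $d=u-a\ge0$ satisfies

$$-\Delta d+\|F_{uu}\|_\infty\, d\ge\varepsilon$$

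with a fixed $\varepsilon>0$. Comparison in unit balls gives $d\ge\rho>0$, and the same holds for $b-u$. The remaining arguments are unchanged. □
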